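\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\no}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[The Hartree Equation at Critical Regularity]{Global Well-Posedness and Scattering for the Defocusing Hartree Equation at Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing Hartree equation with kernel $|x|^{-\gamma}$ on $\R^d$ is shown to be globally well-posed in the scaling-critical space $\dot H^{\gamma/2-1}$ for $3<\gamma<4$ when $d\ge6$, and for $11/3<\gamma<4$ when $d=5$. Solutions of finite mass are shown to scatter. The data may have any size, and neither symmetry nor an a priori bound on the critical norm is assumed. The proof rests on an almost conservation law that holds for times exponentially long in the frequency cutoff.
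\end{abstract}

\keywords{Hartree equation, critical regularity, global well-posedness, scattering, Kato smoothing}
\maketitle

\section{Introduction and Results}

This paper concerns the Cauchy problem for the defocusing Hartree equation
\begin{equation}\label{H}
iu_t+\Delta u=F(u):=(W*|u|^2)u,\qquad W(x)=|x|^{-\gamma},\qquad u(0)=u_0,
\end{equation}
on $\R\times\R^d$, where
\begin{equation}\label{range}
d\ge6\ \text{ and }\ 3<\gamma<4,\qquad\text{or}\qquad d=5\ \text{ and }\ \tfrac{11}3<\gamma<4 .
\end{equation}
Put $s=\frac\gamma2-1\in(\frac12,1)$. The scaling
\begin{equation}\label{scal}
u^K(t,x)=K^{s-\frac d2}u(K^{-2}t,K^{-1}x)
\end{equation}
preserves both the equation and the $\dot H^s$ norm. We prove that every datum in $\dot H^s$ generates a global solution, and that this solution scatters if its mass is finite.

The Hartree equation is the mean-field limit of a system of bosons with pair interaction $W$. It conserves the mass $\no u_2^2$ and the energy
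\[
E(u)=\tfrac12\no{\nabla u}_2^2+\tfrac14\int(W*|u|^2)|u|^2\,dx .
\]
For $2<\gamma<4$, global existence and scattering in $H^1$ are due to Ginibre and Velo \cite{GV80,GV00}; see also Nakanishi \cite{N}. At the two ends of this interval the critical norm is controlled by a conserved quantity. There the large data problem was solved by Miao, Xu and Zhao \cite{MXZ11} for $\gamma=4$, and by Ma, Miao, Rosenzweig and Zheng \cite{MMRZ} for $\gamma=2$. In between there is no such quantity. The $I$-method of \cite{CKSTT} gives global solutions in $H^\sigma$ for $2<\gamma<3$ and $\sigma>\frac{4(\gamma-2)}{3\gamma-4}$ \cite{MXZ09}, which stays away from the critical exponent.

More is known for power nonlinearities. Kenig and Merle \cite{KM} proved scattering for the cubic equation in $\dot H^{1/2}(\R^3)$ under the assumption that this norm stays bounded. Without that assumption, Dodson \cite{D} reached every exponent above the critical one for radial data, by combining the $I$-method with long-time Strichartz estimates. Su and Zhao \cite{SZ} recently removed the symmetry, and Wang \cite{W} did the same for odd powers in the plane; see also \cite{MMSZ}. The arguments of \cite{SZ,W} tolerate a loss that is polynomial in the frequency cutoff, and both papers leave the critical exponent open. The radial cubic equation at the critical exponent is treated in \cite{Rad}. We know of no earlier unconditional result for general large critical data for \eqref{H} with $2<\gamma<4$.

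We now fix notation. The Fourier transform is unitary. Let $\chi$ be smooth and radial, with $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. Set $P_\lambda=\chi(D/\lambda)$, $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$. We use the norms
\[
\no f_{\cH}=\no{\min(|\xi|,|\xi|^s)\widehat f}_2,\qquad
\no u_{S(I)}=\no u_{L^{q_0}(I;L^b)},\quad q_0=\tfrac8{4-\gamma},\quad b=\tfrac{4d}{2d-\gamma}.
\]
A \emph{solution} is a function in $C_t\dot H^s$ that lies in $S(I)$ for compact intervals $I$ and satisfies Duhamel's formula. A \emph{smooth solution} is one with datum in $H^\infty$. Smooth solutions are global, by \cite{GV80} and persistence of regularity.

\begin{theorem}[Global well-posedness and scattering]\label{main}
Assume \eqref{range}. For every $u_0\in\dot H^s(\R^d)$, problem \eqref{H} has a unique solution on $\R$. The map $u_0\mapsto u$ is continuous from $\dot H^s$ to $C(I;\dot H^s)$ for every compact interval $I$. If $u_0\in H^\sigma$ with $\sigma\ge s$, then $u\in S(\R)$ and there exist $u_\pm\in H^\sigma$ such that
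\[
\lim_{t\to\pm\infty}\no{u(t)-e^{it\Delta}u_\pm}_{H^\sigma}=0 .
\]
\end{theorem}

Our method does not cover $2<\gamma\le3$, and we do not prove scattering for data of infinite mass.

Theorem \ref{main} follows from an a priori estimate in which the mass does not appear. Define
\[
\mathcal D_R(f)=\no f_{\cH}+\no{\min(|\xi|,R)\widehat f}_2+E(P_Rf)^{1/2}.
\]

\begin{theorem}[A priori bound for exponentially long times]\label{apr}
Assume \eqref{range}. There are $\eps_0,C>0$, depending only on $d$ and $\gamma$, with the following property. If $R\ge80$, $0<\eps\le\eps_0$, and $u$ is a smooth solution with $\mathcal D_R(u_0)\le\eps$, then
\[
\no{u(t)}_{\cH}\le C\eps\qquad\text{for }0\le t\le e^{R/(80d)} .
\]
\end{theorem}

The exponential is what allows us to reach the critical exponent. The dyadic pieces of a critical datum are square summable, so infinitely often the piece at frequency $2^j$ has size at most $j^{-1/2}$. After rescaling, this permits $R=j^\beta$ with some $\beta>1$. The time that must be covered is only of order $4^j$.

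To prove Theorem \ref{apr}, we split the high frequencies of $u$ into two parts. The first is generated by the low frequencies and stays analytic in a fixed strip for all time. The second carries the rough initial datum and has bounded Strichartz norms. The main obstacle is the long-range part of $W*|u|^2$, which is not bounded in $L^{d/2}$ in terms of the energy. We show from the continuity equation that it is nevertheless smooth in the sense of Kato \cite{K} for waves of frequency $\gtrsim1$. The idea of controlling fast waves by the energy of the slow part, instead of its mass, appears in \cite{SZ,W}, where it is implemented through interaction identities. The final step, a modified energy controlled by a long-time estimate, follows the scheme of \cite{CKSTT,D}.

\head{Structure of the paper.}
Section \ref{s2} contains the smoothing estimates. In Section \ref{s3} we bound, uniformly in time, the solution of a linear equation with a long-range potential and a persistent source. Theorem \ref{apr} is proved in Section \ref{s4} and Theorem \ref{main} in Section \ref{s5}. The local theory is recalled in the appendix.

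\section{Smoothing Estimates for the Free Evolution}\label{s2}

In Sections \ref{s2}--\ref{s4}, $u$ is a smooth solution satisfying
\begin{equation}\label{boot}
\sup_{0\le t\le T}\no{u(t)}_{\cH}\le\eta,
\end{equation}
where $\eta>0$ is small depending on $d$ and $\gamma$. Space-time norms are taken over $[0,T]\times\R^d$. Implicit constants never depend on $\eta$, on $T$ or on the mass of $u$. With $v=P_1u$ and $u^\sharp=u-v$, we have
\begin{equation}\label{vu}
\no{\nabla v}_2+\no v_{2^*}+\no{u^\sharp}_{H^s}\lesssim\eta .
\end{equation}
Hence $\rho=|u|^2$ has norm $O(\eta^2)$ in $L^{d/(d-2)}+L^1$. The letters $r,r'$ will range over $1,2,4,\dots$. For a Schwartz function $\Psi$, Young's inequality gives
\begin{equation}\label{young}
\no{\Psi(\cdot/r)*\rho}_m\lesssim\eta^2r^{2+d/m},\qquad \tfrac d{d-2}\le m\le\infty .
\end{equation}

Fix a radial Schwartz function $\Phi\ge0$ with $\Phi\ge1$ on the unit ball and with $\widehat\Phi$ supported in $|\xi|\le\frac1{100}$. Put
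\[
\mu_r=\Phi(\cdot/r)*\rho,\qquad \omega_a=\jb{\cdot}^{-a}*\rho\lesssim\sum_rr^{-a}\mu_r .
\]
Strichartz estimates and \eqref{young} would give the next bound with $r^4$ in place of $r^3$. The gain comes from the slow motion of the density.

\begin{theorem}[Homogeneous estimate]\label{kato}
If $\widehat f$ is supported in $|\xi|\ge\frac14$, then
\begin{equation}\label{kato1}
\int_0^T\!\!\int\mu_r|e^{it\Delta}f|^2\,dx\,dt\lesssim\eta^2r^3\no f_2^2 .
\end{equation}
\end{theorem}

\begin{proof}
Write $f=\sum_Qf_Q$, where $\widehat f_Q=1_Q\widehat f$ and $Q$ runs over a grid of cubes of side $1/r$. By the Fourier support of $\mu_r$, only equal or adjacent cubes interact in \eqref{kato1}. Since $\mu_r\ge0$, the Cauchy--Schwarz inequality reduces the claim to $f=f_Q$.

Choose $\xi_0\in Q$ with $|\xi_0|\ge\frac14$, and rotate so that $\xi_0=|\xi_0|e_1$. Write $x=(x_1,x')\in\R\times\R^n$, where $n=d-1\ge4$. By Galilean invariance,
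\[
|e^{it\Delta}f(x+2t\xi_0)|=|\phi(t,x)|,\qquad \phi=e^{it\Delta}(e^{-ix\cdot\xi_0}f),
\]
and $\phi$ has frequencies $O(1/r)$.

\begin{lemma}[Line integrals of the density]\label{line}
The function $m_r(t,x')=\int_\R(\mu_r+r^2|\partial_t\mu_r|)\,dx_1$ satisfies
$\no{m_r(t)}_{L^{n/2}(\R^n)}\lesssim\eta^2r^5$ for $0\le t\le T$.
\end{lemma}

We postpone the proof of the lemma. Let $\tilde I=[kr^2,(k+1)r^2]$ and $I=\tilde I\cap[0,T]$. Since $|I|\le r^2$, we have $\sup_I\mu_r\le|I|^{-1}\int_I(\mu_r+r^2|\partial_t\mu_r|)\,dt$. Therefore, for every $x_1$,
\[
\int_I\mu_r(t,x_1+2t|\xi_0|,x')\,dt\le\frac1{2|\xi_0|}\int_\R\sup_{t\in I}\mu_r(t,y_1,x')\,dy_1\le\frac2{|I|}\int_Im_r(t,x')\,dt .
\]
We also have $\sup_{\tilde I}|\phi|^2\lesssim r^{-2}\int_{\tilde I}(|\phi|^2+|r^2\Delta\phi|^2)\,dt$. Let $\no\cdot_*$ be the norm of $L^{2n/(n-2)}_{x'}L^2_{x_1}$. H\"older's inequality in $x'$ and Lemma \ref{line} give
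\begin{equation}\label{win}
\int_I\!\int\mu_r|e^{it\Delta}f|^2\,dx\,dt\lesssim\eta^2r^3\int_{\tilde I}\big(\no\phi_*^2+\no{r^2\Delta\phi}_*^2\big)\,dt .
\end{equation}

The right side is handled by reduction to a Schr\"odinger equation in fewer variables, as in \cite{TV,HM}. The factor $e^{it\partial_1^2}$ does not change the $L^2_{x_1}$ norm. Minkowski's inequality and the endpoint Strichartz estimate on $\R^n$ \cite{KT} then give $\int_\R\no{e^{it\Delta}g}_*^2\,dt\lesssim\no g_2^2$. Summing \eqref{win} over $k$ proves \eqref{kato1}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{line}]
Write $g^\flat(x')=\int|g|\,dx_1$. For a Schwartz function $\Psi$, Young's inequality on $\R^n$ gives
\begin{equation}\label{y2}
\no{(\Psi(\cdot/r)*g)^\flat}_{n/2}\lesssim r^{3+k}\no{g^\flat}_{n/(n-k)},\qquad k=0,1,2 .
\end{equation}
By Minkowski's inequality and Sobolev's inequality in $x'$, we have $\no f_*\lesssim\no{\nabla f}_2$. Hence
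\[
\no{(|f|^2)^\flat}_{n/(n-2)}+\no{(\bar f\nabla f)^\flat}_{n/(n-1)}\lesssim\no{\nabla f}_2^2 .
\]
The bound for $\mu_r$ follows from $\rho\le2|v|^2+2|u^\sharp|^2$, using \eqref{y2} with $k=2$ and $k=0$.

The continuity equation $\rho_t=-2\operatorname{div}\operatorname{Im}(\bar u\nabla u)$ yields
\[
r^2\partial_t\mu_r=-2r\sum_{j=1}^d(\partial_j\Phi)(\cdot/r)*\operatorname{Im}(\bar u\,\partial_ju).
\]
Expand $u=\sum_Hu_H$ over dyadic $H\ge1$, with $u_1=v$ and $u_H=(P_H-P_{H/2})u$ for $H\ge2$. The terms $\bar u_H\nabla u_{H'}$ with $H,H'\le8$ add up to $\overline{P_8u}\,\nabla P_8u$. They contribute $O(\eta^2r^5)$, by \eqref{y2} with $k=1$. Any other term is annihilated by the convolution unless $H\sim H'$ and $H,H'\ge4$. The $L^1$ norms of these terms add up to $O(\no{u^\sharp}_{H^s}^2)$, because $s>\frac12$. They are covered by \eqref{y2} with $k=0$.
\end{proof}

For $a>3$, define
\begin{align*}
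\no\psi_{X_a}&=\no\psi_{L^\infty L^2}+\no\psi_{L^2L^{2^*}}+\eta^{-1}\no{\omega_a^{1/2}\psi}_{L^2L^2},\\
\no G_{Y_a}&=\inf\big\{\no{G_1}_{L^1L^2}+\no{G_2}_{L^2L^{2_*}}+\eta\no{G_3}_{L^2L^2}:\ G=G_1+G_2+\omega_a^{1/2}G_3\big\}.
\end{align*}
A \emph{high-pass multiplier} is convolution with a measure of total variation $O(1)$ whose Fourier transform vanishes for $|\xi|\le\frac14$.

\begin{theorem}[Forced estimate]\label{inh}
Let $a>3$, let $t_0\in[0,T]$ and let $\Pi$ be a high-pass multiplier. Then
\[
\Big\|e^{i(t-t_0)\Delta}\Pi f-i\int_{t_0}^te^{i(t-t')\Delta}\Pi G(t')\,dt'\Big\|_{X_a}\lesssim\no f_2+\no G_{Y_a}.
\]
\end{theorem}

\begin{proof}
Summing \eqref{kato1} against $r^{-a}$ and using the Strichartz estimates gives the bound for $f$. The bound for $G_1$ follows by Minkowski's inequality, and all bounds in $L^\infty L^2$ follow by duality. The bound from $L^2L^{2_*}$ to $L^2L^{2^*}$ is proved in \cite{KT}.

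It remains to estimate
\[
B(G,H)=\iint_{t'<t}\big\langle e^{-it'\Delta}\Pi G(t'),e^{-it\Delta}H(t)\big\rangle\,dt'\,dt
\]
when at least one argument carries a weight. The region $t'>t$ is treated in the same way. We use the argument of \cite{KT}. Decompose $\{t'<t\}$ into Whitney squares, and let $B_\ell$ be the contribution of those of side $\ell\in2^{\mathbb Z}$. If $\frac1{p_j}=\frac12+\frac{y_j}d$, then
\begin{equation}\label{whit}
|B_\ell(G,H)|\lesssim\ell^{\,1-\frac{y_1+y_2}2}\no G_{L^2L^{p_1}}\no H_{L^2L^{p_2}}
\end{equation}
for all $(y_1,y_2)$ near $(1,1)$. Indeed, \eqref{whit} holds on $[0,1]^2$ by the Strichartz estimates and H\"older's inequality in time. It holds at $(\frac d2,\frac d2)$ by the dispersive estimate, and we interpolate.

Let $H=\mu_r^{1/2}h$. By \eqref{young}, $\no H_{p_2}\lesssim\eta r^{1+y_2}\no h_2$. Apply \eqref{whit} with $y_1=1$ and with $y_2$ on either side of $1$. Alternatively, apply on each square the duals of \eqref{kato1} and of the endpoint Strichartz estimate. For some $c>0$, these bounds give
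\[
|B_\ell(G,H)|\lesssim\eta\min\big(r^{3/2},\,r^3\ell^{c},\,r^3\ell^{-c}\big)\no G_{L^2L^{2_*}}\no h_{L^2L^2}.
\]
Summation over $\ell$ produces the constant $\eta r^{3/2}\log(2r)$. The same holds with the roles of $G$ and $H$ exchanged.

If also $G=\mu_{r'}^{1/2}g$, we use \eqref{kato1} on both sides, or else the bound $\no G_{2_*}\lesssim\eta r'^2\no g_2$. Summing over $\ell$ as before,
\[
|B(G,H)|\lesssim\eta^2(rr')^{3/2}\log(2rr')\no g_{L^2L^2}\no h_{L^2L^2}.
\]
Since $\omega_a^{1/2}\lesssim\sum_rr^{-a/2}\mu_r^{1/2}$ and $a>3$, these bounds can be summed in $r$ and $r'$.
\end{proof}

Let $\cV$ be a complex or matrix potential with $|\cV|\lesssim\omega_a$. Then $\no{\cV\psi}_{Y_a}\lesssim\eta^2\no\psi_{X_a}$, so for small $\eta$ this term can be absorbed. Thus, if $\psi\in X_a$ solves $(i\partial_t+\Delta)\psi=\Pi(\cV\psi+G)$ with $\psi(t_0)=\Pi f$, then
\begin{equation}\label{pert}
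\no\psi_{X_a}\lesssim\no f_2+\no G_{Y_a}.
\end{equation}

\section{Linear Estimates with a Long-Range Potential}\label{s3}

We call $\cV$ a \emph{potential of order} $a$ if
\begin{equation}\label{ord}
\cV=\sum_r\cV_r,\qquad \cV_r=r^{-a}\,\Psi_r(\cdot/r)*\rho,
\end{equation}
where the matrix functions $\Psi_r$ lie in a fixed bounded subset of the Schwartz class and have Fourier support in $|\xi|\le2$. Then $|\cV|\lesssim\omega_a$ and $|\nabla\cV|\lesssim\omega_{a+1}$. The adjoint $\cV^*$ also has order $a$.

Let $\no f_{\ell^pL^2}$ be the $\ell^p$ norm of the sequence $\no f_{L^2(Q)}$, where $Q$ runs over the unit lattice cubes. For $q\le2\le p$ we have $\ell^qL^2\subset L^q\cap L^2$ and $L^p+L^2\subset\ell^pL^2$. In this section $\Pi=P_L-P_{1/4}$ with $L\ge4$, and constants do not depend on $L$.

\begin{theorem}[Persistent sources]\label{pers}
Assume \eqref{range}. There are exponents $p,q$ satisfying
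\begin{equation}\label{pq}
2^*\le p\le d,\qquad \tfrac12\le\tfrac1q<\tfrac12+\tfrac2d,\qquad \tfrac1q\le\tfrac3p
\end{equation}
with the following property. If $\cV$ has order $\gamma$ and $z\in C_tL^2$ solves $(i\partial_t+\Delta)z=\Pi(\cV z+G)$ with $z(0)=0$, then
\[
\no z_{L^\infty\ell^pL^2}\lesssim\no G_{L^\infty\ell^qL^2}.
\]
\end{theorem}

\begin{proof}
Denote by $U_{\cV}(t,t_0)f$ the solution of $(i\partial_t+\Delta)\psi=\Pi(\cV\psi)$ with $\psi(t_0)=\Pi f$. Let $\phi$ solve $(i\partial_t+\Delta)\phi=\cV^*\Pi\phi$ with $\phi(t_0)=f$. Then $\Pi\phi=U_{\cV^*}(t,t_0)f$ and $\frac d{dt}\langle z,\phi\rangle=-i\langle G,\Pi\phi\rangle$. So it suffices to prove, for potentials of order $\gamma$, that
\begin{equation}\label{dual}
\int_0^T\no{U_{\cV}(t,t_0)f}_{\ell^{q'}L^2}\,dt\lesssim\no f_{\ell^{p'}L^2}.
\end{equation}
We use two lemmas, whose proofs are given below.

\begin{lemma}[Integrated decay]\label{LA}
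Let $d\ge6$, $3<a<4$ and $\frac12<\theta<1$. For potentials of order $a$, \eqref{dual} holds with $\frac1p=\frac{1-\theta}2$ and $\frac1q=\frac12+\frac{1+\theta}d$.
\end{lemma}

\begin{lemma}[Pointwise decay]\label{LB}
Let $d\ge5$ and $a>4$. For potentials of order $a$ and $2\le p\le d$,
\begin{equation}\label{disp}
\no{U_{\cV}(t,t_0)f}_p\lesssim|t-t_0|^{-d(\frac12-\frac1p)}\no f_{p'} .
\end{equation}
\end{lemma}

Note that \eqref{disp} with $p>2^*$ implies \eqref{dual} with $q=p'$. Indeed, the decay rate is then integrable at infinity, and for $|t-t_0|\le1$ we use the $L^2$ bound in \eqref{pert}.

\smallskip\noindent\emph{The case $d\ge7$.} As $\theta\downarrow\frac12$ in Lemma \ref{LA}, we have $p\to4$ and $\frac1q\to\frac12+\frac3{2d}<\frac34$. Thus \eqref{pq} holds for $\theta$ close to $\frac12$.

\smallskip\noindent\emph{The case $d=6$.} Fix $0<\delta<\gamma-3$. Replace $r^{-\gamma}$ by $r^{-\zeta}$ in \eqref{ord}, where $3+\delta\le\operatorname{Re}\zeta\le4+\delta$. The resulting potentials have order $\operatorname{Re}\zeta$. Their propagators are holomorphic in $\zeta$, and are uniformly bounded on $L^2$ by \eqref{pert}.

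On the left edge of the strip we use Lemma \ref{LA}, where $\frac3p-\frac1q\to0$ as $\theta\downarrow\frac12$. On the right edge we use Lemma \ref{LB} with $p=q'=\frac72$, where $\frac3p-\frac1q=\frac17$. If $\theta$ is close to $\frac12$, Stein's interpolation theorem gives \eqref{dual} at $\zeta=\gamma$ with exponents satisfying \eqref{pq}.

\smallskip\noindent\emph{The case $d=5$.} We use the same family, with $\delta$ so small that $\gamma-3-\delta>\frac23$. Interpolate the $L^2$ bound on the left edge with \eqref{disp} for $p=5$ on the right edge. At $\zeta=\gamma$ this gives \eqref{disp} for an exponent $p_0$ with decay rate $\frac32(\gamma-3-\delta)>1$. Hence $p_0>2^*$. A further interpolation with the $L^2$ bound allows $p=q'=\min(p_0,4)$, which satisfies \eqref{pq}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LA}]
Let $\psi=U_{\cV}(t,t_0)f$ and $\tau=t-t_0$. Suppose first that $f$ is supported in a unit cube with center $x_0$. The Galilean operator
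\[
J=x-x_0+2i\tau\nabla=2i\tau\,e^{i|x-x_0|^2/4\tau}\,\nabla\,e^{-i|x-x_0|^2/4\tau}
\]
commutes with $i\partial_t+\Delta$, and $\Pi'=[x,\Pi]$ is a vector of high-pass multipliers. We have $J\psi(t_0)=\Pi((x-x_0)f)+\Pi'f$ and
\[
(i\partial_t+\Delta)J\psi=\Pi\big(\cV J\psi+2i\tau(\nabla\cV)\psi\big)+\Pi'(\cV\psi).
\]
The norm $\no{J\psi}_{X_a}$ is finite, by Gronwall's inequality and the compact frequency support. By Cauchy--Schwarz, $|\nabla\cV|\lesssim\omega_a^{1/2}\omega_{a+2}^{1/2}$. Theorem \ref{inh} and \eqref{pert} therefore give
\begin{equation}\label{Jest}
\no{J\psi}_{X_a}\lesssim\no f_2+\eta^2\no{J\psi}_{X_a}+\eta\no{\tau\,\omega_{a+2}^{1/2}\psi}_{L^2L^2}.
\end{equation}

Now $a+2<d$ and $\operatorname{div}(x\jb x^{-a-2})\ge(d-a-2)\jb x^{-a-2}$. Integration by parts yields Hardy's inequality
\[
\int\jb{x-y}^{-a-2}|g|^2\,dx\lesssim\int\jb{x-y}^{-a}|\nabla g|^2\,dx .
\]
Apply it to $g=e^{-i|x-x_0|^2/4\tau}\psi$ and integrate against $\rho(t,y)\,dy$. This gives
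\[
\tau^2\int\omega_{a+2}|\psi|^2\,dx\lesssim\int\omega_a|J\psi|^2\,dx .
\]
So the last term in \eqref{Jest} is also $O(\eta^2\no{J\psi}_{X_a})$, and $\no{J\psi}_{X_a}\lesssim\no f_2$.

Sobolev's inequality for $g$ gives $|\tau|\no\psi_{2d/(d-4)}\lesssim\no{J\psi}_{2^*}$. Summing over cubes, and using \eqref{pert} again, we have for general $f$
\[
\no{\tau\psi}_{L^2L^{2d/(d-4)}}\lesssim\no f_{\ell^1L^2},\qquad \no\psi_{L^2L^{2^*}}\lesssim\no f_{\ell^2L^2}.
\]
Complex interpolation yields $\no{|\tau|^\theta\psi}_{L^2L^{q'}}\lesssim\no f_{\ell^{p'}L^2}$. Since $\theta>\frac12$, Cauchy--Schwarz in time controls the part $|\tau|\ge1$ of \eqref{dual}. The $L^2$ bound controls the part $|\tau|\le1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LB}]
We apply the argument of Journ\'e, Soffer and Sogge \cite{JSS} at each scale $r$. By \eqref{pert} and interpolation it suffices to treat $p=d$. We consider $t>t_0$, the other case being symmetric, and translate time so that $t_0=0$. Put $\kappa=\frac d2-1>1$ and
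\[
M(\psi)=\sup_{0\le t\le\tau}\tau^\kappa\no{e^{i(\tau-t)\Delta}\psi(t)}_d .
\]
By \eqref{young},
\[
\no{\widehat{\cV_r}}_1\lesssim r^{-d/2}\no{\cV_r}_2\lesssim\eta^2r^{2-a},\qquad \no{\cV_r}_{d/(d-2)}\lesssim\eta^2r^{2-a+2\kappa}.
\]
We estimate $e^{i(\tau-t')\Delta}(\cV_r\psi)(t')$ in two ways. First, we expand $\cV_r$ in plane waves and use $\no{e^{it\Delta}(e^{ix\cdot\xi}g)}_d=\no{e^{it\Delta}g}_d$. Second, we use the free dispersive estimate, H\"older's inequality and $\no{\psi(t')}_d\le t'^{-\kappa}M(\psi)$. The two bounds combine to
\[
\no{e^{i(\tau-t')\Delta}(\cV_r\psi)(t')}_d\lesssim\eta^2M(\psi)\,\tau^{-\kappa}r^{2-a}\min\Big(1,\frac{r^{2}}{\min(t',\tau-t')}\Big)^{\kappa}.
\]
The integral over $0<t'<\tau$ is $O(\eta^2M(\psi)\tau^{-\kappa}r^{4-a})$, which is summable in $r$. So each step of the Duhamel expansion multiplies $M$ by $O(\eta^2)$. The first term satisfies $M(e^{it\Delta}\Pi f)\lesssim\no f_{d'}$, and we sum the series.
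\end{proof}

\section{The A Priori Bound: Proof of Theorem \ref{apr}}\label{s4}

Put $L=R/20\ge4$. Suppose that \eqref{boot} holds for some $T\le e^{L/(4d)}$. We shall prove
\begin{equation}\label{impr}
\sup_{0\le t\le T}\no{u(t)}_{\cH}\le C_1(\eps+\eta^3),
\end{equation}
with $C_1\ge1$ depending only on $d$ and $\gamma$. For $\eta=4C_1\eps$ and small $\eps$, the right side is at most $\eta/2$. Theorem \ref{apr} then follows by continuity in $T$. We write $X=X_\gamma$ and $\omega=\omega_\gamma$.

\head{Decomposition of the nonlinearity.}
Let
\[
V=(P_{1/8}W)*\rho,\qquad W_1=W-P_{1/8}W,\qquad \cN(f)=(W_1*|f|^2)f,
\]
so that $F(u)=Vu+\cN(u)$. Since $\widehat{W_1}$ is a smooth symbol, $|W_1|\lesssim W_0:=|x|^{-\gamma}\jb x^{-d}\in L^1$.

For a function $f$ with bounded frequency support and $\sigma\in\R^d$ with $|\sigma|\le1$, write $f_\sigma=f(\cdot+i\sigma)$. The function $\partial^\alpha V_\sigma$ is obtained from $\rho$ by the multiplier $c|\xi|^{\gamma-d}(i\xi)^\alpha e^{-\sigma\cdot\xi}\chi(8\xi)$. Decomposing this multiplier with the cutoffs $\chi(r\xi)-\chi(2r\xi)$ shows that $\partial^\alpha V_\sigma$ is a potential of order $\gamma$, uniformly in $\sigma$.

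The high frequencies solve
\begin{equation}\label{sharp}
(i\partial_t+\Delta)u^\sharp=Vu^\sharp+G_0+(1-P_1)\cN(u),\qquad G_0=[V,P_1]u .
\end{equation}
Since $V$ has frequencies at most $\frac14$, each term on the right has frequencies at least $\frac34$. For the same reason $G_0$ has frequencies at most $3$, and $G_0=[V,P_1]u'$ with $u'=(P_4-P_{1/4})u$.

Take $p,q$ from Theorem \ref{pers}, and let $\frac1m=\frac1q-\frac12$. Then $d/m<2$. The kernel formula for the commutator and \eqref{young} give
\begin{equation}\label{G0}
\no{G_0}_q\lesssim\no{\nabla V}_m\no{u'}_2\lesssim\eta^3\sum_rr^{1-\gamma+d/m}\lesssim\eta^3 .
\end{equation}

We also record a consequence of Cauchy--Schwarz. Let $k\ge0$ be even, and let $f_1,\dots,f_4$ be any ordering of nonnegative functions $g_1,g_2,\psi_1,\psi_2$. After possibly exchanging $g_1$ and $g_2$,
\begin{equation}\label{CS}
\int\big(k*(f_1f_2)\big)f_3f_4\,dx\le\prod_{j=1}^2\Big(\int(k*g_j^2)\psi_j^2\,dx\Big)^{1/2}.
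\end{equation}
Set $\mathcal L=L^{2d/(d-2s)}+L^d$. Then $\no u_{\mathcal L}\lesssim\eta$ and $L^p\subset\mathcal L$. The Hardy--Littlewood--Sobolev and Young inequalities give
\begin{equation}\label{W0}
\no{W_0*|g|^2}_{d/2}\lesssim\no g_{\mathcal L}^2 .
\end{equation}
By \eqref{CS}, \eqref{W0} and duality, for each $j\in\{1,2,3\}$,
\begin{equation}\label{tri}
\no{(W_1*(f_1\bar f_2))f_3}_{2_*}\lesssim\no{f_j}_{2^*}\prod_{i\ne j}\no{f_i}_{\mathcal L}.
\end{equation}

\head{Estimation of the analytic part.}
With $\Pi=P_L-P_{1/4}$, define $z$ by
\begin{equation}\label{z}
(i\partial_t+\Delta)z=\Pi\big[Vz+G_0+(1-P_1)\cN(v+z)\big],\qquad z(0)=0 .
\end{equation}
Here $V$, $G_0$ and $v$ are given. Thus \eqref{z} is an ordinary differential equation in the space of $L^2$ functions with frequencies at most $2L$. Put
\[
\no f_{A^p}=\sup_{|\sigma|\le1}\sum_{|\alpha|\le d}\no{\partial^\alpha f_\sigma}_{\ell^pL^2}.
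\]
The space $H^d(Q)$ is an algebra, $(\bar f)_\sigma=\overline{f_{-\sigma}}$, $W_1\in L^1$ and $\frac1q\le\frac3p$. Therefore
\[
\no{\cN(f)}_{A^q}\lesssim\no f_{A^p}^3 .
\]
The functions $v$ and $G_0$ have frequencies $O(1)$. So \eqref{vu}, \eqref{G0} and Bernstein's inequality give $\no v_{A^p}\lesssim\eta$ and $\no{G_0}_{A^q}\lesssim\eta^3$.

By the Leibniz rule, the vector $(\partial^\alpha z_\sigma)_{|\alpha|\le d}$ solves a system with a matrix potential of order $\gamma$. On any interval $[0,T']\subset[0,T]$ where $z$ exists, Theorem \ref{pers} gives
\[
\no z_{L^\infty A^p}\lesssim\eta^3+\big(\eta+\no z_{L^\infty A^p}\big)^3 .
\]
Continuity in $T'$ yields the first of the bounds
\begin{equation}\label{zb}
\no z_{L^\infty A^p}\lesssim\eta^3,\qquad \sup_{|\sigma|\le1}\no{z_\sigma}_{L^\infty L^2}\lesssim T\eta^3 .
\end{equation}
The second follows from \eqref{pert}, with the source placed in $L^1L^2$. In particular $z$ exists on all of $[0,T]$. Sobolev embedding on unit cubes also gives
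\begin{equation}\label{coef}
\no{v+z}_{L^\infty\mathcal L}+\no{\nabla(v+z)}_{L^\infty\mathcal L}\lesssim\eta .
\end{equation}

The truncation in \eqref{z} produces the error $\mathcal E=(1-P_L)g$, where $g=Vz+\cN(v+z)$. We have $\no{g_\sigma}_2\lesssim(1+T)\eta^3$. Taking $\sigma=\pm e_j$, we get the same bound for $\no{e^{|\xi|/\sqrt d}\widehat g}_2$. Hence
\begin{equation}\label{err}
\no{\mathcal E}_{L^1H^1}\lesssim(1+T)^2Le^{-L/\sqrt d}\,\eta^3\lesssim\eta^3 .
\end{equation}
This is the only place where the restriction on $T$ is used.

\head{Estimation of the remainder.}
Let $w=u-v-z$. By \eqref{sharp} and \eqref{z},
\[
(i\partial_t+\Delta)w=(1-P_{1/4})\big[Vw+(1-P_1)\big(\cN(u)-\cN(v+z)\big)+\mathcal E\big],\qquad w(0)=u^\sharp(0).
\]
The difference $\cN(u)-\cN(v+z)$ is a sum of trilinear terms in $v+z$ and $w$, each with at least one factor $w$. Both functions are $O(\eta)$ in $L^\infty\mathcal L$. So \eqref{pert}, \eqref{tri} and \eqref{err} give $\no w_X\lesssim\eps+\eta^3+\eta^2\no w_X$. Thus
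\[
\no w_X\lesssim\eps_1:=\eps+\eta^3 .
\]

Next apply $\delta_yf=f(\cdot+y)-f$ to the equation, with $|y|\le1$. Since $\omega(x+y)\lesssim\jb y^4\omega(x)$, translation by $y$ has norm $O(\jb y^2)$ on $X$, and $|\delta_yV|\lesssim|y|\omega$. When $\delta_y$ falls on a factor $w$ in a trilinear term, we put that factor in $L^2L^{2^*}$. When it falls on $v+z$, we use \eqref{coef} and put a factor $w$ in $L^2L^{2^*}$. We obtain
\[
\no{\delta_yw}_X\lesssim\no{\delta_yw(0)}_2+\eta^2\no{\delta_yw}_X+|y|\big(\eta^2\no w_X+\eta^3\big).
\]
We absorb the second term, and for $|y|>1$ we use the translation bound. This gives
\begin{equation}\label{dw}
\no{\delta_yw}_X\lesssim\no{\delta_yu^\sharp(0)}_2+\eps_1|y|\jb y^2,\qquad y\in\R^d .
\end{equation}

Put $l=P_{2L}u$ and $h=u-l$. Then $h=(1-P_{2L})w$, because $v$ and $z$ have frequencies at most $2L$. We claim that
\begin{equation}\label{hb}
\no h_{L^\infty H^s}\lesssim\eps_1,\qquad \no h_X\lesssim\eps_1/R .
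\end{equation}
For the first bound, square \eqref{dw} and integrate against $|y|^{-d-2s}dy$ over $|y|\le1$. For the second, write $-h$ as the integral of $\delta_yw$ against the kernel of $P_{2L}$. Then use \eqref{dw} together with $\no{\delta_yu_0}_2\lesssim(|y|+R^{-1})\eps$, which follows from $\mathcal D_R(u_0)\le\eps$.

\head{Estimation of the modified energy.}
Let $\tilde u=P_Ru=l+P_Rh$ and $\mathcal R=P_RF(u)-F(\tilde u)$. Then
\[
\Big|\frac d{dt}E(\tilde u)\Big|\le|\langle\mathcal A,\mathcal R\rangle|,\qquad \mathcal A=-\Delta\tilde u+F(\tilde u).
\]
With $k_R=R^d\jb{Rx}^{-2d}$, define
\[
\mathsf u=|u|+k_R*|u|,\qquad \mathsf h=|h|+k_R*|h|,\qquad \mathcal Q(t)=\int(W*\mathsf u^2)\,\mathsf h^2\,dx .
\]
We have $W\lesssim\jb\cdot^{-\gamma}+W_0$ and $k_R*\jb\cdot^{-\gamma}\lesssim\jb\cdot^{-\gamma}$. By \eqref{W0} and the definition of $X$,
\begin{equation}\label{Qb}
\int_0^T\mathcal Q\,dt\lesssim\eta^2\no h_X^2 .
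\end{equation}
If $g$ is one of $l$, $P_Rh$, $\tilde u$, then $|g|+R^{-2}|\Delta g|\lesssim\mathsf u$. Since $\frac\gamma2=s+1$, Hardy's inequality also gives
\begin{equation}\label{sup}
\no{W*|g|^2}_\infty\lesssim\no g_{\dot H^{\gamma/2}}^2\lesssim R^2 .
\end{equation}
Substitute $u=l+h$ and write $\mathcal R=\mathcal R_0+\dots+\mathcal R_3$, where $\mathcal R_j$ has degree $j$ in $h$. Since $l$ has frequencies at most $R/5$, we have $\mathcal R_0=0$.

Consider $\mathcal R_2$ and $\mathcal R_3$. By \eqref{sup} and $k_R*k_R\lesssim k_R$, we have $|\mathcal A|+|P_R\mathcal A|\lesssim R^2\mathsf u$. Also $|h|\lesssim\mathsf u$. Thus \eqref{CS} gives $|\langle\mathcal A,\mathcal R_2+\mathcal R_3\rangle|\lesssim R^2\mathcal Q$.

For $\mathcal R_1$, split
\[
\mathcal A=\big(-\Delta l+F(l)\big)-\Delta P_Rh+\big(F(\tilde u)-F(l)\big).
\]
The first part is unchanged by $P_R$. Its pairing with $\mathcal R_1$ therefore consists of integrals with one factor $(1-P_R)h$ and at most five factors $l$. These vanish by frequency support. The pairing with the second part is $O(R^2\mathcal Q)$ by \eqref{CS}.

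Finally, up to an outer $P_R$, both $F(\tilde u)-F(l)$ and $\mathcal R_1$ are sums of terms $(W*(f_1\bar f_2))f_3$. In each term one factor is $O(\mathsf h)$, while the other two are $O(\mathsf u)$ and satisfy \eqref{sup}. Since
\[
|W*(f_1\bar f_2)|^2\le(W*|f_1|^2)(W*|f_2|^2),
\]
each term has squared $L^2$ norm $O(R^2\mathcal Q)$. So the third pairing is $O(R^2\mathcal Q)$ as well.

Integrating in time and using \eqref{Qb} and \eqref{hb}, we find $E(\tilde u(t))\le\eps^2+C\eta^2\eps_1^2$. The potential energy is nonnegative and $l=P_{2L}\tilde u$. Hence
\[
\no{u(t)}_{\cH}\le\no{\nabla\tilde u(t)}_2+\no{h(t)}_{H^s}\lesssim\eps_1 .
\]
This is \eqref{impr}, and Theorem \ref{apr} is proved. \qed

\section{Global Well-Posedness and Scattering: Proof of Theorem \ref{main}}\label{s5}

By time reversal we consider only $t\ge0$. In view of Lemma \ref{loc}, it suffices to prove global existence, and to prove $u\in S([0,\infty))$ when $u_0\in H^s$.

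\head{Choice of the scale.}
For $u_0\in\dot H^s$, define
\[
\kappa_j^2=2^{(2s-2)j}\int\min(|\xi|,2^j)^2|\widehat{u_0}|^2\,d\xi .
\]
Since $0<s<1$, we have $\sum_j\kappa_j^2\lesssim\no{u_0}_{\dot H^s}^2$. So $\kappa_j^2\le1/j$ for infinitely many $j\ge1$, and we let $j\to\infty$ along these values. As $s>\frac12$, we can fix $\beta$ with $1<\beta<\frac1{2-2s}$. Set
\[
R=j^\beta,\qquad K=2^j/R,\qquad T=e^{R/(80d)} .
\]
Then $T$ grows faster than every power of $2^j$.

The datum $u_0^K$ of the rescaled solution \eqref{scal} satisfies
\[
\no{\min(|\xi|,R)\widehat{u_0^K}}_2=R^{1-s}\kappa_j\to0,\qquad
\no{u_0^K}_{\cH}^2=\int\min\Big(\frac{|\xi|}K,1\Big)^{2-2s}|\xi|^{2s}|\widehat{u_0}|^2\,d\xi\to0 .
\]
The bound $\no{W*|f|^2}_{d/2}\lesssim\no f_{\dot H^s}^2$ implies $E(f)\lesssim(1+\no f_{\dot H^s}^2)\no{\nabla f}_2^2$. Therefore $\mathcal D_R(u_0^K)\to0$.

Fix a small $\eps>0$, and take $j$ so large that $\mathcal D_R(u_0^K)<\eps$. The functional $\mathcal D_R$ is continuous on $\dot H^s$. We approximate $u_0^K$ by $H^\infty$ data and use Theorem \ref{apr} and Lemma \ref{loc}(iii). This gives
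\begin{equation}\label{fin}
\no{u^K(t)}_{\cH}\le C\eps\quad\text{for all $t\in[0,T]$ in the lifespan of }u^K .
\end{equation}

\head{Global existence.}
Suppose that $u$ has a finite maximal time $T_+$. Take $j$ so large that $K^2T_+<T$. By \eqref{fin}, $u^K$ is bounded in $L^{2d/(d-2s)}+L^{2^*}$. Hence $W*|u^K|^2$ is bounded in $L^{d/2}+L^{d/(\gamma-2)}$. Since $\gamma>3$, H\"older's inequality shows that $F(u^K)$ is bounded in $L^1+L^2$.

Duhamel's formula and Bernstein's inequality now give $\no{P_1u^K(t)}_{\dot H^s}\lesssim\no{u_0}_{\dot H^s}+T$. For every $t_0\in[0,K^2T_+)$, we use Lemma \ref{loc}(i) for the high frequencies and Bernstein's inequality for the low ones:
\[
\no{e^{i(t-t_0)\Delta}u^K(t_0)}_{S([t_0,t_0+\tau])}\lesssim\eps+\tau^{1/q_0}\big(\no{u_0}_{\dot H^s}+T\big).
\]
If $\eps$ is small, the left side is at most $\delta_0$ for some $\tau>0$ independent of $t_0$. By Lemma \ref{loc}(ii), the solution extends past $K^2T_+$. This is a contradiction.

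\head{Scattering.}
Let $u_0\in H^s$ and put $M=1+\no{u_0^K}_2^2=1+K^{2s}\no{u_0}_2^2$. We use the interaction Morawetz inequality for \eqref{H} \cite{GV10,MXZ09}. For smooth solutions in dimension $d\ge4$, it states that
\[
\int_0^T\big\||\nabla|^{\frac{3-d}2}|u|^2\big\|_2^2\,dt\lesssim\no{u_0}_2^2\sup_{[0,T]}\no u_{\dot H^{1/2}}^2 .
\]
By smooth approximation, Theorem \ref{apr} and Fatou's lemma, the left side is $O(M^2)$ for $u^K$.

Let $y=\gamma-\frac32\in(1,\frac d2)$. Sobolev's inequality gives $\no{W*\rho}_{d/y}\lesssim\no{|\nabla|^{(3-d)/2}\rho}_2$. With $\frac1m=\frac12+\frac yd$, the function $g(t)=\no{F(u^K(t))}_m$ therefore satisfies $\no g_{L^2(0,T)}\lesssim M^{3/2}$. Since $y>1$, Young's inequality gives the same bound for
\[
\Gamma(t)=\int_0^t\jb{t-t'}^{-y}g(t')\,dt' .
\]
Choose $t_1\in[T/2,T]$ with $\Gamma(t_1)\lesssim M^{3/2}T^{-1/2}$. For $t\ge t_1$, write
\[
e^{i(t-t_1)\Delta}u^K(t_1)=e^{i(t-t_1)\Delta}(1-P_1)u^K(t_1)+P_1e^{it\Delta}u_0^K+\psi(t),
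\]
where
\[
\psi(t)=-i\int_0^{t_1}e^{i(t-t')\Delta}P_1F(u^K(t'))\,dt' .
\]

We estimate the three terms in $S([t_1,\infty))$. The first is $O(\eps)$ by \eqref{fin}. By scaling, the second is bounded by a multiple of $\no{e^{it\Delta}u_0}_{S([T/(2K^2),\infty))}$, which tends to zero as $j\to\infty$.

The third term is a free wave, with $L^2$ norm at most $2M^{1/2}$ by conservation of mass. The dispersive and Bernstein inequalities give $\no{\psi(t)}_\infty\lesssim\Gamma(t_1)$ for $t\ge t_1$. For $\theta=2s/d$, the pair $((1-\theta)q_0,(1-\theta)b)$ is Strichartz admissible. By H\"older's inequality,
\[
\no\psi_{S([t_1,\infty))}\lesssim M^{\frac{1-\theta}2}\big(M^{3/2}T^{-1/2}\big)^\theta\to0\qquad\text{as }j\to\infty .
\]

For small $\eps$ and large $j$, Lemma \ref{loc}(ii) gives $u^K\in S([t_1,\infty))$. Hence $u\in S([0,\infty))$. Lemma \ref{loc}(iii), with exponents $0$ and $\sigma$, now gives scattering in $H^\sigma$. Theorem \ref{main} is proved. \qed

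\appendix
\section{The Local Theory}

The following facts are standard, and the method is that of Cazenave and Weissler \cite{CW90,CW92}. We include the argument because we need $\delta_0$ to be independent of the size of the datum.

\begin{lemma}[Local theory]\label{loc}
There is $\delta_0=\delta_0(d,\gamma)>0$ such that the following hold for every interval $I\ni t_0$.
\begin{enumerate}
\item[(i)] $\no{e^{it\Delta}f}_{S(\R)}\lesssim\no f_{\dot H^s}$.
\item[(ii)] If $f\in\dot H^s$ and $\no{e^{i(t-t_0)\Delta}f}_{S(I)}\le\delta_0$, then there is a solution on $I$ with $u(t_0)=f$ and $\no u_{S(I)}\le2\delta_0$. Solutions are determined by their data.
\item[(iii)] Let $u\in S(I)$ be a solution. If $u(t_0)\in\dot H^\sigma$ with $\sigma\ge0$, then $e^{-it\Delta}u(t)$ is continuous in $\dot H^\sigma$ and has limits at the ends of $I$. If $f_n\to u(t_0)$ in $\dot H^s$, then the corresponding solutions exist on $I$ for large $n$ and converge to $u$ in $\dot H^s$, uniformly on $I$.
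\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Strichartz and Sobolev inequalities, since $\frac2{q_0}+\frac db=\frac d2-s$.

Let $F(f_1,f_2,f_3)=(W*(f_1\bar f_2))f_3$. This form maps $(L^b)^3$ to $L^{b'}$ by the Hardy--Littlewood--Sobolev inequality. The operator $e^{it\Delta}:L^{b'}\to L^b$ has norm $O(|t|^{-\gamma/4})$. Fractional integration in time gives
\begin{equation}\label{A1}
\Big\|\int_{t_0}^te^{i(t-t')\Delta}F(f_1,f_2,f_3)\,dt'\Big\|_{S(I)}\lesssim\prod_j\no{f_j}_{S(I)}.
\end{equation}
The pair $(8/\gamma,b)$ is admissible. The fractional Leibniz rule gives, for $\sigma\ge0$,
\begin{equation}\label{A2}
\no{|\nabla|^\sigma F(f_1,f_2,f_3)}_{L^{(8/\gamma)'}L^{b'}}\lesssim\sum_j\no{|\nabla|^\sigma f_j}_{L^{8/\gamma}L^b}\prod_{i\ne j}\no{f_i}_{S(I)}.
\end{equation}

By \eqref{A1}, the Duhamel map is a contraction on the ball of radius $2\delta_0$ in $S(I)$. By \eqref{A2} with $\sigma=s$, the iterates have bounded Strichartz norms at the level $\dot H^s$. This proves existence in (ii). Uniqueness follows from \eqref{A1} on short intervals.

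For (iii), split $I$ into finitely many intervals on which $\no u_S$ is small. On each of them, \eqref{A2} and the Strichartz estimates bound $|\nabla|^\sigma F(u)$ in $L^{(8/\gamma)'}L^{b'}$. This gives the continuity and the limits. Applied to differences, \eqref{A1} gives convergence in $S$, and then \eqref{A2} gives convergence in $\dot H^s$.
\end{proof}

\end{document}
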